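\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hX}{\widehat{X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
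\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Multiple Structures and Exceptional Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a connected compact curve $C$ in a complex space or algebraic
space, of any dimension and with any singularities, can be contracted to a
point if and only if every locally Cohen-Macaulay curve of large multiplicity
$m$ supported on $C$ has arithmetic genus at most $-m$. In pure dimension $n$,
the largest genus in multiplicity $\geq m$ either stays bounded below or has
order $-m$ or $-m^{n/(n-1)}$. We also show that a connected closed subset of
any dimension in a projective variety can be contracted if and only if its
formal neighborhood has finite dimensional higher cohomology, and deduce an
algebraic converse to the Andreotti-Grauert finiteness theorem for
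pseudoconcave manifolds.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Since the time of Castelnuovo, the curves that can be blown down on a smooth
surface have been recognized by numerical data. Mumford \cite{mumford} showed
that the intersection form on the components of an exceptional curve $C$ is
negative definite. Grauert \cite{grauert} proved the converse for complex
surfaces, and Artin \cite{artin62,artin70} treated the algebraic case. The
intersection form is, up to a factor, the quadratic part of the arithmetic
genus $p_a(Z)=1+\frac{1}{2}(Z^2+K\cdot Z)$, so these theorems can be read as
statements about the genus of the non-reduced curves $Z$ supported on $C$. In a
space of higher dimension the components of $C$ have no intersection form, but
the curves $Z$ still have a genus.

Less is known in higher dimension. A compact subset is exceptional if some
scheme structure on it has ample conormal sheaf \cite{grauert,artin70}, but
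this theorem does not say when such a structure exists, and the reduced
structure need not work. For instance, Laufer \cite{laufer} found exceptional
rational curves in smooth threefolds with normal bundle
$\OO(1)\oplus\OO(-3)$. Reid \cite[\S 5]{reid} showed that a rational curve with
normal bundle $\OO\oplus\OO(-2)$ either contracts or moves, and that no
infinitesimal neighborhood of fixed order tells the two cases apart. We
consider the following two questions. \\

{\bf Question 1:} Is there a numerical condition that is necessary and
sufficient for a curve to be exceptional in a space of arbitrary dimension? \\

{\bf Question 2:} Can an exceptional set of arbitrary dimension be recognized
from the cohomology of its formal neighborhood? \\

Nakayama \cite{nakayama} and Ando \cite{ando} found inequalities satisfied by
the normal bundle of a smooth exceptional curve. Jim\'enez \cite{jimenez} gave
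a contraction criterion for nonsingular curves by means of descending chains of
defining ideals, and Zerger \cite{zerger} treated certain chains of rational
curves in smooth threefolds. When a birational contraction of a threefold with
fibres of dimension at most one and no higher direct images is already given,
Donovan and Wemyss \cite{dw} decide whether it is small by noncommutative
deformation theory. Brown and Wemyss \cite[\S 1.5]{bw} record as open the
question of what should replace Artin's criterion in higher dimension, noting
that only special cases such as that of \cite{jimenez} were known. The model
for Question 2 is Narasimhan's theorem \cite{narasimhan} that a complex space
with finite dimensional higher cohomology is a modification of a Stein space,
together with its algebraic analogue due to Goodman and Hartshorne \cite{gh}.
Both of these concern an open neighborhood, which has to be found first.

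We answer Question 1 in Theorem \ref{criterion}: a connected compact curve $C$
is exceptional if and only if
$$p_a(Z)\leq -m(Z)$$
for every locally Cohen-Macaulay curve $Z$ supported on $C$ whose multiplicity
$m(Z)$ is large enough. In other words, the genus of $Z$ must be smaller than
that of $m(Z)$ disjoint lines. Nothing is assumed about the singularities of
$C$ or of the ambient space, or about the characteristic, and the bound is
sharp. For the proof we choose a multiple structure that maximizes $p_a+m$
(\S \ref{large}) and use a vanishing theorem for tensor products
(\S \ref{vanishing}) to show that its conormal sheaf is ample. This choice is a
variational form of the chains of ideals in \cite{jimenez}, made as one chooses
the first term of a Harder-Narasimhan filtration.

Next we find the possible rates at which the genus can decrease (Theorem
\ref{rates}). In a space of pure dimension $n$, let $G(m)$ be the supremum of
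the genera of the curves of multiplicity at least $m$ supported on $C$. Then
$G(m)$ is bounded below, or has order $-m$, or has order $-m^{n/(n-1)}$, and
the last case occurs exactly when $C$ is exceptional. The main point, proved in
\S \ref{fibres}, is that if $G(m)$ tends to $-\infty$, however slowly, then
there are enough formal functions to exhibit $C$ as a fibre. It follows that an
isolated curve is exceptional as soon as the genus tends to $-\infty$.

Finally, Theorem \ref{cohom} answers Question 2 for subsets of projective
varieties: a connected closed subset is exceptional if and only if the higher
cohomology groups of coherent sheaves on its formal neighborhood are finite
dimensional, and it is enough to test finitely many line bundles. Here the
ideal with ample conormal sheaf comes from Beilinson's resolution of the
diagonal (\S \ref{finite}). By duality we characterize the open subsets of a
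smooth projective $n$-fold on which all vector bundles from the $n$-fold have
finite dimensional cohomology in degrees below $n-1$ (Corollary
\ref{concave}). Our criteria are not algorithms, since they involve infinitely
many thickenings, and we do not address the conjecture on noncommutative
deformation algebras made in \cite{bw}. \\

\noindent{\bf Notation and conventions} \newline
The ground field $k$ is algebraically closed. A {\it space} $X$ is either a
Hausdorff complex space, in which case $k=\mathbb{C}$, or a separated algebraic
space of finite type over $k$. We consider connected, nowhere dense closed
subspaces $Y\subset X$ that are reduced, compact (that is, proper) and of
positive dimension. We write $C$ for $Y$ when the dimension is one. The set $Y$
is {\it exceptional} if there are a proper morphism of spaces $f:X\to X'$ and a
point $p\in X'$ such that $Y=f^{-1}(p)$ as a set and $f$ is an isomorphism over
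$X'-\{p\}$.

The ideal of $Y$ is $\II$, the subspace defined by $\II^r$ is $Y_r$, and the
formal completion along $Y$ is $\hX$. In every case below the $Y_r$ are
projective, so by GAGA we may regard them as schemes and $\hX$ as a noetherian
formal scheme. For a coherent sheaf $\FF$ on $\hX$ we have
$H^j(\hX,\FF)=\varprojlim H^j(Y_r,\FF/\II^r\FF)$, because inverse systems of
finite dimensional vector spaces satisfy the Mittag-Leffler condition. An {\it
ideal of definition} is a coherent ideal $\JJ$ with
$\II^r\subset\JJ\subset\II$ for some $r$. A line bundle on $\hX$ is called
ample if it is ample on $Y$. A coherent sheaf $\FF$ on $Y$ is ample if $\OO(1)$
is ample on $\PP(\FF)=\Proj(\mathrm{Sym}\,\FF)$.

\section{Multiple structures of large genus}\label{large}

The aim here is to turn a bound on the genus into positivity of an ideal sheaf.
In this section and the next two, $\fX$ is any noetherian formal scheme over
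$k$ whose reduced subscheme $C$ is connected, projective and of dimension one.
We keep the notation $\II$ and $C_r$. Since $C$ has dimension one, $H^2$
vanishes on $\fX$ and $H^1$ is right exact.

Let $\GG$ be a coherent sheaf on $\fX$ that is killed by a power of $\II$. Its
{\it multiplicity} $m(\GG)$ is the sum of the lengths of its stalks at the
generic points of $C$. Both $m$ and the Euler characteristic $\chi$ are
additive in exact sequences. If $m(\GG)=0$, then $\chi(\GG)$ is the length of
$\GG$.

By a {\it subscheme} we mean a closed subscheme $W$ of some $C_r$, possibly
empty, and we write $m(W)=m(\OO_W)$ and $\chi(W)=\chi(\OO_W)$. A {\it curve
supported on $C$} is a subscheme $Z$ without embedded or isolated points. It
need not contain every component of $C$, and its arithmetic genus is
$p_a(Z)=1-\chi(Z)$. Removing the embedded and isolated points of a subscheme
$W$ leaves a curve $W^{\circ}$ with
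\begin{equation}\label{purify}
m(W^{\circ})=m(W), \qquad \chi(W^{\circ})\leq\chi(W).
\end{equation}
We say that {\it the genus tends to $-\infty$} if for every integer $g$ the
curves supported on $C$ with $p_a\geq g$ have bounded multiplicity. By
(\ref{purify}), every set of subschemes on which $\chi$ is bounded above then
has bounded multiplicity.

\begin{lemma}\label{bounded}
If $W$ is a subscheme with $m(W)\leq r$, then $\chi(W)\geq -h^1(\OO_{C_r})$.
\end{lemma}

\begin{proof}
By (\ref{purify}) we may assume that $W$ is a curve. The sheaf $\II^r\OO_W$
vanishes at the generic points of $W$, whose local rings have length at most
$r$, and so it is zero. Thus $W\subset C_r$ and
$h^1(\OO_W)\leq h^1(\OO_{C_r})$.
\end{proof}

\begin{defn}
Let $t$ be $0$ or $1$. A coherent sheaf $\FF$ on $\fX$ is {\it $t$-positive} if
$\chi(\GG)>t\,m(\GG)$ for every nonzero coherent quotient $\GG$ of $\FF$ that
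is killed by a power of $\II$.
\end{defn}

\begin{prop}\label{extremal}
With the notation above:
\begin{enumerate}
\item If $p_a(Z)\leq -m(Z)$ for all curves $Z$ supported on $C$ of sufficiently
large multiplicity, then $\fX$ has a $1$-positive ideal of definition.
\item If the genus tends to $-\infty$, then every power $\II^r$, $r\geq 1$,
contains a $0$-positive ideal of definition.
\end{enumerate}
\end{prop}

\begin{proof}
In the first case set $t=1$ and $W_0=\emptyset$, and in the second set $t=0$
and $W_0=C_r$. Write $\chi_t=\chi-t\,m$. In either case the hypothesis and
(\ref{purify}) show that the subschemes $W$ with $\chi_t(W)\leq\chi_t(W_0)$
have bounded multiplicity, so $\chi_t$ is bounded below on them by Lemma
\ref{bounded}. We may therefore choose a subscheme $W\supset W_0$ for which
$\chi_t(W)$ is as small as possible and, subject to this, $m(W)$ is as large as
possible. Let $\JJ$ be its ideal.

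A quotient $\GG$ of $\JJ$ killed by a power of $\II$ has the form $\JJ/\JJ'$,
where $\JJ'$ is the ideal of a subscheme $W'\supset W$. Hence
$$\chi_t(\GG)=\chi_t(W')-\chi_t(W)\geq 0.$$
If equality holds, then $m(W')=m(W)$ by the choice of $W$. In that case
$m(\GG)=\chi(\GG)=0$, so $\GG=0$. This shows that $\JJ$ is $t$-positive.

It remains to see that $\JJ\subset\II$ in the first case. Otherwise $\JJ$ has a
nonzero image $\GG\subset\OO_D$ for some irreducible component $D$ of $C$. Then
$\chi(\GG)\leq h^0(\OO_D)=1=m(\GG)$, which contradicts $1$-positivity.
\end{proof}

\section{A vanishing theorem for tensor products}\label{vanishing}

A $0$-positive sheaf can have nonzero $H^1$, as a special line bundle of degree
$g$ on a smooth curve of genus $g$ shows. We now prove that a tensor product of
two such sheaves cannot, however singular and non-reduced the curve may be.
Studying $H^1$ through the image of a map to the dualizing sheaf is a familiar
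device; see for example \cite{cfhr}.

\begin{prop}\label{tensor}
Let $W$ be a projective scheme of dimension one, and let $\FF$ and $\FF'$ be
coherent sheaves on $W$ all of whose nonzero coherent quotients have positive
Euler characteristic. Then $H^1(W,\FF\otimes\FF')=0$.
\end{prop}

\begin{proof}
Let $\omega$ be the dualizing sheaf of $W$, so that
$\Hom(\GG,\omega)\cong H^1(\GG)^*$ for all coherent $\GG$
\cite[III, 7.5]{AG}, and set $\GG^D=\mathcal{H}om(\GG,\omega)$. Call a sheaf
pure if it has no nonzero subsheaf of finite length. By duality $\omega$ is
pure, and hence so is every $\GG^D$.

Fix an ample line bundle $L$ and define $\deg\GG$ by
$\chi(\GG\otimes L^a)=a\deg\GG+\chi(\GG)$. If $\GG$ is pure, then
$H^0(\GG\otimes L^{-a})=0$ for $a\gg0$. For large $a$ we therefore have
$$\chi(\GG^D\otimes L^a)=h^0(\GG^D\otimes L^a)=h^1(\GG\otimes L^{-a})
=-\chi(\GG\otimes L^{-a}).$$
Comparing coefficients gives
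\begin{equation}\label{dual}
\deg\GG^D=\deg\GG, \qquad \chi(\GG^D)=-\chi(\GG).
\end{equation}

Suppose that $H^1(\FF\otimes\FF')\neq0$, so that there is a nonzero pairing
$\FF\otimes\FF'\to\omega$. Let $\GG$ be the image of $\FF\to(\FF')^D$ and let
$\GG'$ be the image of $\FF'\to\FF^D$. These sheaves are nonzero and pure. They
are the quotients of $\FF$ and $\FF'$ by the two kernels of the pairing, so the
pairing induces injections
$$\GG\hookrightarrow(\GG')^D, \qquad \GG'\hookrightarrow\GG^D.$$
By (\ref{dual}) all four sheaves have the same degree, and so the first
injection has cokernel of finite length. It follows that
$\chi(\GG)\leq\chi((\GG')^D)=-\chi(\GG')$. This is impossible, because
$\chi(\GG)$ and $\chi(\GG')$ are both positive.
\end{proof}

\begin{corollary}\label{square}
If $\JJ$ is a $0$-positive ideal on $\fX$, then $H^1(\fX,\JJ^2)=0$.
\end{corollary}

\begin{proof}
For each $r$, the sheaf $\JJ^2/\II^r\JJ^2$ is a quotient of the tensor square
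of $\JJ/\II^r\JJ$. Apply Proposition \ref{tensor} on $C_r$ and pass to the
limit.
\end{proof}

\begin{corollary}\label{ample}
If $\FF$ is a $1$-positive sheaf on $\fX$, then $\FF\otimes\OO_C$ is ample.
\end{corollary}

\begin{proof}
Let $\nu:\Gamma\to C$ be the normalization of a component, and let $\EE$ be the
quotient of $\nu^*\FF$ by its torsion. Ampleness of a line bundle can be
checked after a finite surjection and on reduced irreducible components, and
$\PP(\nu^*\FF)$ is the union of $\PP(\EE)$ and finitely many fibres over
$\Gamma$. It is therefore enough to prove that the bundle $\EE$ is ample when
it is nonzero.

Let $\QQ$ be a quotient of $\EE$ of positive rank. The image $\GG$ of
$\FF\to\nu_*\QQ$ has finite colength, so
$$\chi(\QQ)\geq\chi(\GG)>m(\GG)=\rank\QQ.$$
Thus for every point $p\in\Gamma$ all nonzero quotients of $\EE(-p)$ have
positive Euler characteristic. Proposition \ref{tensor} gives
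$H^1(\EE\otimes\EE(-p-q))=0$ for all $p$ and $q$, so $\EE\otimes\EE(-p)$ is
globally generated. Hence $\mathrm{Sym}^2\EE$ is a quotient of a sum of copies
of $\OO_\Gamma(p)$, and $\EE$ is ample.
\end{proof}

\section{Curves that are formal fibres}\label{fibres}

This section describes $\fX$ when the genus tends to $-\infty$. By a {\it
model} of $\fX$ we mean a projective scheme $T$ over a ring
$A=k[[t_1,\dots,t_s]]$ whose completion along the closed fibre is $\fX$. We
write $\fm$ for the maximal ideal of $A$. The fibres of a model have dimension
at most one by semicontinuity. Coherent sheaves on $T$ and on $\fX$ correspond
to each other and have the same cohomology \cite[III, 5.1.2 and 5.1.6]{ega}.

A model exists as soon as finitely many global functions $f_1,\dots,f_s$
generate an ideal of definition. Indeed, these functions define a proper adic
morphism $\fX\to\Spf A$. An ample line bundle on $C$ lifts to $\fX$ because the
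obstructions lie in the groups $H^2(\II^r/\II^{r+1})=0$, and so Grothendieck's
algebraization theorem \cite[III, 5.4.5]{ega} applies.

\begin{prop}\label{model}
The following conditions are equivalent.
\begin{enumerate}
\item The genus tends to $-\infty$.
\item $\fX$ has a model and $H^1(\fX,\OO_\fX)$ is finite dimensional.
\item There are constants $\varepsilon>0$ and $c$ such that
$\chi(Z)\geq\varepsilon\,m(Z)-c$ for all curves $Z$ supported on $C$.
\end{enumerate}
\end{prop}

\begin{proof}
$(1)\Rightarrow(2)$ By Proposition \ref{extremal}(2) and Corollary
\ref{square}, every power of $\II$ contains an ideal of definition $\KK$ with
$H^1(\KK)=0$. If $W$ is the subscheme defined by $\KK$, then
\begin{equation}\label{lift}
H^0(\OO_\fX)\to H^0(\OO_W) \mbox{ is surjective, and }
H^1(\OO_\fX)\cong H^1(\OO_W).
\end{equation}
In particular, $H^1(\OO_\fX)$ is finite dimensional.

Let $\fa\subset\II$ be the ideal sheaf generated by $H^0(\II)$. Since $\fX$ is
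noetherian, finitely many sections $f_1,\dots,f_s$ generate $\fa$. Hence
$H^1(\fa)$ is a quotient of $H^1(\OO_\fX)^s$ and is finite dimensional. Let
$\fY\subset\fX$ be the formal subscheme defined by $\fa$. As $C$ is reduced and
connected, $H^0(\OO_\fX)=k\oplus H^0(\II)=k\oplus H^0(\fa)$, and therefore
$$h^0(\OO_\fY)\leq 1+h^1(\fa)<\infty.$$

Now $\fY$ has reduced subscheme $C$ and also satisfies condition (1), so we may
apply (\ref{lift}) to $\fY$. We obtain subschemes
$W_1\subset W_2\subset\cdots$ of $\fY$ with
$$\fY\cap C_i\subset W_i \quad\mbox{and}\quad
\chi(W_i)\leq h^0(\OO_{W_i})\leq h^0(\OO_\fY).$$
By (1) the multiplicities $m(W_i)$ are bounded, hence eventually constant. From
that point on $\chi(W_i)$ increases at every strict inclusion, so the sequence
$W_i$ is stationary. Thus $\II^r\OO_\fY=\II^{r+1}\OO_\fY$ for large $r$, and
Nakayama's lemma gives $\II^r\subset\fa$. The functions $f_1,\dots,f_s$
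generate an ideal of definition, so $\fX$ has a model.

$(2)\Rightarrow(3)$ Let $F$ be the closed fibre of a model $T$. Given $Z$, let
$\mathfrak{b}$ be the kernel of $A\to H^0(\OO_Z)$. A composition series of
$A/\mathfrak{b}$ filters $\OO_T/\mathfrak{b}\OO_T$ by at most $h^0(\OO_Z)$
quotients of $\OO_F$. Since $\OO_Z$ is a quotient of $\OO_T/\mathfrak{b}\OO_T$,
we get $m(Z)\leq h^0(\OO_Z)\,m(F)$. Together with
$h^1(\OO_Z)\leq h^1(\OO_\fX)$ this gives
$\chi(Z)\geq m(Z)/m(F)-h^1(\OO_\fX)$.

The implication $(3)\Rightarrow(1)$ is clear.
\end{proof}

There are two kinds of models, according to whether or not the closed fibre is
the only fibre of dimension one.

\begin{prop}\label{twokinds}
Let $T$ be a model of $\fX$ and let $L$ be an ample line bundle on $T$.
\begin{enumerate}
\item If all fibres other than the closed fibre are finite, then some ideal of
definition is a quotient of a finite sum of copies of $L$.
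\item Otherwise there are an integer $m_0>0$ and subschemes $W_j$, $j\geq1$,
such that $\chi(W_j)\leq m(W_j)=j\,m_0$.
\end{enumerate}
\end{prop}

\begin{proof}
In the first case $T-C$ is finite over $\Spec A-\{\fm\}$, so the global
sections of $L^{-1}$ on $T$ generate $L^{-1}$ at all points of $T-C$. These
sections vanish on the reduced curve $C$ because $L$ is ample. Hence the image
of $H^0(L^{-1})\otimes_A L\to\OO_T$ gives an ideal of definition.

In the second case the closed set of points of $\Spec A$ with one-dimensional
fibre contains a prime $\mathfrak{p}$ with $\dim A/\mathfrak{p}=1$. Let
$S\subset T$ be the reduced closure of a one-dimensional component of the fibre
over $\mathfrak{p}$, and choose $t\in\fm-\mathfrak{p}$. The ring
$A/\mathfrak{p}$ is finite over $k[[t]]$. Thus $S$ is an integral scheme, flat
and projective over $k[[t]]$, whose generic fibre $S_K$ is an integral curve
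over $K=k((t))$. Let $W_j\subset S$ be defined by $t^j$. By flatness
$$m(W_j)=j\,m(W_1), \qquad \chi(W_j)=j\,\chi(W_1)=j\,\chi(\OO_{S_K})\leq j\,e,$$
where $e$ is the degree over $K$ of the field $K'=H^0(\OO_{S_K})$. It now
suffices to show that $m(W_1)\geq e$.

Since $K$ is complete and $k$ is algebraically closed, $K'/K$ is totally
ramified. Write $t=u\tau^e$, where $\tau\in K'$ and both $u$ and $u^{-1}$ are
integral over $k[[t]]$. Let $\eta$ be the generic point of a one-dimensional
component of $W_1$. The order function $\ord$ of the one-dimensional local
domain $\OO_{S,\eta}$ is a homomorphism from the multiplicative group of its
fraction field to $\mathbb{Z}$, and it is non-negative on elements integral
over $\OO_{S,\eta}$ \cite[1.2 and A.3]{fulton}. Therefore $\ord(u)=0$, and the
length of $\OO_{W_1,\eta}$ is the positive integer $\ord(t)=e\ord(\tau)$. This
gives $m(W_1)\geq e$.
\end{proof}

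In the first case the genus decreases faster than any linear function of the
multiplicity, by the following estimate.

\begin{lemma}\label{growth}
Let $L$ be an ample line bundle on $\fX$, and let $\JJ$ be an ideal of
definition that is a quotient of a finite sum of copies of $L$. Set
$c=h^1(\OO_\fX/\JJ)$. Then for every curve $Z$ supported on $C$ and every
$r\geq0$,
$$\chi(Z)\geq r\,\bigl(m(Z)-m(\OO_\fX/\JJ^r)\bigr)-c\,m(Z).$$
\end{lemma}

\begin{proof}
The sheaf $\GG_j=\JJ^j\OO_Z/\JJ^{j+1}\OO_Z$ is a quotient of a finite sum of
copies of $L^j\otimes\OO_\fX/\JJ$. Adding the summands one at a time, we filter
$\GG_j$ by sheaves $L^j\otimes\OO_W$ with $\OO_W$ a quotient of $\OO_\fX/\JJ$.
For these we have $\chi(W)\geq-c$, and $\chi(W)\geq0$ if $m(W)=0$. Hence
$$\chi(L^j\otimes\OO_W)\geq j\,m(W)+\chi(W)\geq(j-c)\,m(W).$$
Summing gives $\chi(Z)\geq\sum_j j\,m(\GG_j)-c\,m(Z)$. The lemma follows
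because $\sum_{j<r}m(\GG_j)\leq m(\OO_\fX/\JJ^r)$.
\end{proof}

\section{Neighborhoods with finite cohomology}\label{finite}

We now allow the reduced subscheme $Y$ of the noetherian formal scheme $\fX$ to
be any connected projective scheme of positive dimension. The goal is to
construct an ideal as in Lemma \ref{growth} from a finiteness hypothesis on
cohomology. Castelnuovo-Mumford regularity derives global generation from the
vanishing of cohomology, and it can be approached through the resolution of the
diagonal \cite{beilinson,totaro}. We run that argument on the whole system of
thickenings $Y_r$, with finite dimensionality in place of vanishing.

Call an inverse system $(M_r)$ of coherent sheaves on a fixed projective space,
or of finite dimensional vector spaces, {\it stable} if it is isomorphic to a
constant system as a pro-object. We use three standard facts.
\begin{enumerate}
\item[(a)] Stable systems are closed under kernels, cokernels and extensions
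(this is dual to the statement for ind-objects in \cite[\S 8.6]{ks}). Hence the
middle term of a five-term exact sequence is stable if the other four are.
\item[(b)] A system of finite dimensional vector spaces whose limit is finite
dimensional is stable. This follows from the Mittag-Leffler condition.
\item[(c)] If a stable system has surjective transition maps, then almost all
of them are isomorphisms. Indeed, a pro-isomorphism from a constant system $M$
gives maps $M\to M_r$ that are surjective for all $r$ and injective for large
$r$.
\end{enumerate}

\begin{prop}\label{diagonal}
Let $L$ be an ample line bundle on $\fX$ that is generated by $N+1$ global
sections. Suppose that $H^q(\fX,L^{-a})$ is finite dimensional for $q\geq1$ and
$1\leq a\leq N+1$. Then some ideal of definition is a quotient of a finite sum
of copies of $L$.
\end{prop}

\begin{proof}
The sections define compatible finite morphisms $\pi_r:Y_r\to P=\PP^N$. Put
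$\FF_r=\pi_{r*}(L^{-1}|_{Y_r})$, and let $\GG_r$ be the cokernel of the
evaluation map $H^0(\FF_r)\otimes\OO_P\to\FF_r$. We will show that the system
$(\GG_r)$ is stable, and then that the sections of $L^{-1}$ generate the
required ideal.

By (b), the systems $H^q(\FF_r(-a))$ are stable for $q\geq1$ and
$0\leq a\leq N$. Tensor the exact sequences of vector bundles
$$0\to\Omega_P^{p+1}(p-a)\to\OO_P(-1-a)^{\oplus\binom{N+1}{p+1}}
\to\Omega_P^p(p-a)\to0$$
with $\FF_r$ and take cohomology. Using (a) and descending induction on $p$,
starting from $\Omega_P^{N+1}=0$, we find that the systems
$H^q(\FF_r\otimes\Omega_P^p(p-a))$ are stable for $q\geq1$ and
$0\leq a<p\leq N$. Combining the case $a=0$ with the stability of
$H^q(\FF_r)$, we see that
$$\BB^{p,q}_r=H^q(\FF_r\otimes\Omega_P^p(p))\otimes\OO_P(-p)$$
is a stable system for $q\geq1$ and $0\leq p\leq N$.

Let $u$ and $v$ be the projections of $P\times P$. Beilinson's resolution of
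the diagonal $\Delta$ breaks into exact sequences
$$0\to\KK^{p+1}\to u^*\Omega_P^p(p)\otimes v^*\OO_P(-p)\to\KK^p\to0,
\qquad 0\leq p\leq N,$$
with $\KK^0=\OO_\Delta$ and $\KK^{N+1}=0$. By induction on $p$, each $\KK^p$ is
flat over $P$ via $u$, so these sequences stay exact after tensoring with
$u^*\FF_r$. Set $\RR^{p,q}_r=R^qv_*(\KK^p\otimes u^*\FF_r)$. We obtain exact
sequences of inverse systems
\begin{equation}\label{five}
\RR^{p+1,q}\to\BB^{p,q}\to\RR^{p,q}\to\RR^{p+1,q+1}\to\BB^{p,q+1}.
\end{equation}
A second descending induction on $p$ shows that $\RR^{p,q}$ is stable whenever
$q\geq1$. For $p=q=0$, the second map in (\ref{five}) is the evaluation map of
$\RR^{0,0}_r=\FF_r$. Hence $(\GG_r)$ is the kernel of
$\RR^{1,1}\to\BB^{0,1}$, and it is stable by (a).

The transition maps of $(\GG_r)$ are surjective, so by (c) there is an $s$ such
that $\GG_r\to\GG_s$ is an isomorphism for all $r\geq s$. The kernel of
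$\FF_r\to\FF_s$ then maps to zero in $\GG_r$. Since $\pi_r$ is affine, this
implies that $\II^sL^{-1}/\II^rL^{-1}$ lies in the subsheaf of $L^{-1}|_{Y_r}$
generated by global sections.

Let $\JJ$ be the image of $H^0(\fX,L^{-1})\otimes L\to\OO_\fX$. Finitely many
sections already give this image. By the Mittag-Leffler condition,
$H^0(Y_r,L^{-1})$ and $H^0(\fX,L^{-1})$ have the same image in
$H^0(Y_{s+1},L^{-1})$ when $r$ is large. The last paragraph now gives
$\II^s\subset\JJ+\II^{s+1}$, so $\II^s\subset\JJ$ by Nakayama's lemma. Finally
$\JJ\subset\II$, because $H^0(Y,L^{-1})=0$ when $Y$ is reduced and all its
components have positive dimension.
\end{proof}

\section{The exceptional sets}\label{main}

We return to a subset $Y$ of a space $X$ and assemble the preceding results.
The contractions themselves are supplied by the following theorem, due to
Grauert \cite[\S 3, Satz 8]{grauert} for complex spaces and to Artin
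\cite[3.1 and 6.2]{artin70} for algebraic spaces. (Grauert's spaces are
reduced, but the existence of a strongly pseudoconvex neighborhood depends only
on the reduced space.)

\begin{thm}[Grauert, Artin]\label{ga}
If there is an ideal of definition $\JJ$ such that $\JJ\otimes\OO_Y$ is ample,
then $Y$ is exceptional.
\end{thm}

In particular, $Y$ is exceptional if some ideal of definition is a quotient of
a finite sum of copies of an ample line bundle. In the other direction we need
the following.

\begin{lemma}\label{excmodel}
If $C\subset X$ is an exceptional curve, then $\hX$ has a model all of whose
fibres other than the closed fibre are finite.
\end{lemma}

\begin{proof}
Let $f:X\to X'$ contract $C$ to $p$. Generators of the maximal ideal of the
complete local ring at $p$ generate an ideal of definition of $\hX$, and so
give a model $T$ over a power series ring $A$ that maps onto this local ring.
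The sheaves $\Omega_{T/A}$ and $\Omega_{X/X'}$ have the same completion, and
the second is supported on $C$. Hence $\Omega_{T/A}$ is killed by a power of
$\fm$, and $T$ is unramified over $A$ away from the closed fibre.
\end{proof}

\begin{thm}\label{criterion}
Let $C$ be a connected compact curve in a space $X$, and let $L$ be an ample
line bundle on $\hX$. The following conditions are equivalent.
\begin{enumerate}
\item $C$ is exceptional.
\item $H^1(\hX,L^{-2})$ is finite dimensional.
\item $p_a(Z)\leq-m(Z)$ for every curve $Z$ supported on $C$ of sufficiently
large multiplicity.
\end{enumerate}
\end{thm}

\begin{proof}
We saw in \S \ref{fibres} that such an $L$ always exists.

$(1)\Rightarrow(2)$ On the model of Lemma \ref{excmodel}, $H^1(L^{-2})$ is a
finitely generated $A$-module supported at the closed point.

$(2)\Rightarrow(3)$ Let $c=h^1(\hX,L^{-2})$. Since $H^1$ is right exact, every
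curve $Z$ supported on $C$ satisfies $\chi(L^{-2}|_Z)\geq-c$. Therefore
$$\chi(Z)\geq\chi(L^{-2}|_Z)+2\,m(Z)\geq 2\,m(Z)-c,$$
and $p_a(Z)\leq-m(Z)$ once $m(Z)>c$.

$(3)\Rightarrow(1)$ Proposition \ref{extremal}(1) gives a $1$-positive ideal of
definition $\JJ$. The sheaf $\JJ\otimes\OO_C$ is ample by Corollary
\ref{ample}, and Theorem \ref{ga} applies.
\end{proof}

For the next statement, define the non-increasing function
$$G(m)=\sup\{\,p_a(Z): Z \mbox{ is a curve supported on } C
\mbox{ and } m(Z)\geq m\,\},$$
which may take the value $+\infty$.

\begin{thm}\label{rates}
Let $C$ be a connected compact curve in a space $X$ of pure dimension $n\geq2$.
Then exactly one of the following holds, where $\varepsilon$ and $c$ are
positive constants and $m$ is large.
\begin{enumerate}
\item $G(m)\geq-c$.
\item $-m-c\leq G(m)\leq-\varepsilon\,m$.
\item $-c\,m^{n/(n-1)}\leq G(m)\leq-\varepsilon\,m^{n/(n-1)}$.
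\end{enumerate}
The third case occurs if and only if $C$ is exceptional. The second occurs if
and only if $H^1(\hX,\OO_{\hX})$ is finite dimensional and $\hX$ has a model
with a one-dimensional fibre other than the closed fibre.
\end{thm}

\begin{proof}
The three cases are mutually exclusive. If the first fails, then the genus
tends to $-\infty$, so by Proposition \ref{model} there is a model and
$H^1(\OO_{\hX})$ is finite dimensional. We examine the two kinds of models in
turn.

Suppose that $H^1(\OO_{\hX})$ is finite dimensional and that a model has a
second one-dimensional fibre. Proposition \ref{model}(3) gives the upper bound
in (2). For the lower bound, take $j=\lceil m/m_0\rceil$ in Proposition
\ref{twokinds}(2). The curve $W_j^{\circ}$ has multiplicity at least $m$ and
genus at least $1-jm_0>-m-m_0$.

Suppose instead that a model has no second one-dimensional fibre. Let $\JJ$ be
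the ideal given by Proposition \ref{twokinds}(1); then $C$ is exceptional by
Theorem \ref{ga}. The scheme $E=\Proj\bigoplus\JJ^j/\JJ^{j+1}$ is a Cartier
divisor in the blow-up of $X$ along $\JJ$, so it has pure dimension $n-1$, and
it maps onto $C$. For large $j$, it follows that
$\chi(\JJ^j/\JJ^{j+1})=\chi(\OO_E(j))$ is a polynomial of degree at most $n-1$,
and that $m(\JJ^j/\JJ^{j+1})$ is a nonzero polynomial of degree $n-2$. If $V_r$
is the subscheme defined by $\JJ^r$, there are therefore constants $a,b>0$ such
that for all large $r$
$$a\,r^{n-1}\leq m(V_r)\leq b\,r^{n-1}, \qquad \chi(V_r)\leq b\,r^n.$$
The curves $V_r^{\circ}$ with $r=\lceil(m/a)^{1/(n-1)}\rceil$ give the lower
bound in (3). Given a curve $Z$ of large multiplicity, apply Lemma
\ref{growth} with $r=\lfloor(m(Z)/2b)^{1/(n-1)}\rfloor$. Then
$m(V_r)\leq m(Z)/2$, so
$$\chi(Z)\geq\Bigl(\frac{r}{2}-h^1(\OO_{V_1})\Bigr)m(Z),$$
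which gives the upper bound in (3).

By Lemma \ref{excmodel}, every exceptional curve has a model of the kind just
considered. Since the three cases exclude each other, both characterizations
follow.
\end{proof}

Call $C$ {\it isolated} if there is no closed subspace
$\mathcal{W}\subset X\times B$, proper and flat over a smooth pointed curve
$(B,0)$, whose fibre over $0$ is one-dimensional and supported on $C$ while the
other fibres are disjoint from $C$.

\begin{corollary}\label{isolated}
An isolated curve is exceptional if and only if the genus tends to $-\infty$.
\end{corollary}

\begin{proof}
One implication is contained in Theorem \ref{criterion}. Suppose that the genus
tends to $-\infty$ and that $C$ is not exceptional. By Proposition \ref{model}
and Theorem \ref{ga} we are in the second case of Proposition \ref{twokinds},
and we use the notation of its proof. The function $t$ embeds $W_j$ in
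$X\times\Spec k[t]/(t^j)$ as a flat family. These families define a formal arc
in the Douady space of $X$, or in its Hilbert space \cite[6.2]{artin69b}. By
Artin approximation \cite{artin68,artin69a} there is a family $\mathcal{W}$
over a smooth pointed curve $(B,0)$ with local parameter $t$ that agrees with
$W_2$ modulo $t^2$.

Let $D=\mathcal{W}\cap(C\times B)$. The function $t\in\fm$ vanishes on $C$, so
$t\OO_D=t^2\OO_D$ along the fibre over $0$. By Nakayama's lemma and properness,
$D$ lies in that fibre after we shrink $B$. Thus $C$ is not isolated.
\end{proof}

We turn to subsets of arbitrary dimension. The line bundle in the next theorem
exists, for example, whenever $X$ is quasi-projective.

\begin{thm}\label{cohom}
Let $Y$ be a connected compact subset of a space $X$. Suppose that on a
neighborhood of $Y$ there is a line bundle $L$ that is generated by $N+1$
sections and is ample on $Y$. The following conditions are equivalent.
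\begin{enumerate}
\item $Y$ is exceptional.
\item $H^q(\hX,\widehat{\FF})$ is finite dimensional for all $q\geq1$ and all
coherent sheaves $\FF$ defined near $Y$.
\item $H^q(\hX,\widehat{L}^{-a})$ is finite dimensional for $q\geq1$ and
$1\leq a\leq N+1$.
\end{enumerate}
\end{thm}

\begin{proof}
If $f$ contracts $Y$ to $p$, then for $q\geq1$ the sheaf $R^qf_*\FF$ is
coherent and supported at $p$. Its completion is $H^q(\hX,\widehat{\FF})$ by
the theorem on formal functions (\cite[III, 3.1]{bs} for complex spaces,
\cite[V, 3.1]{knutson} for algebraic spaces). Hence (1) implies (2), and (2)
clearly implies (3). Proposition \ref{diagonal} and Theorem \ref{ga} show that
(3) implies (1).
\end{proof}

The complement of an exceptional set in a compact complex manifold of dimension
$n$ is strongly pseudoconcave, so vector bundles on it have finite dimensional
cohomology in degrees below $n-1$ by the theorem of Andreotti and Grauert
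\cite{andreotti}. For algebraic cohomology this property characterizes such
complements.

\begin{corollary}\label{concave}
Let $U$ be a nonempty open subset of a smooth projective variety $X$ of
dimension $n$. Then $H^i(U,\EE)$ is finite dimensional for all $i\leq n-2$ and
all vector bundles $\EE$ on $X$ if and only if every connected component of
$X-U$ is a point or an exceptional set.
\end{corollary}

\begin{proof}
Let $Y=X-U$, and let $\hX$ be the completion along $Y$. By Serre duality,
$H^q(Y_r,\EE^\vee\otimes\omega_X)$ is dual to $\Ext^{n-q}(\OO_{Y_r},\EE)$.
Passing to the limit, as in \cite[III, \S 3]{ample}, we see that
$H^q(\hX,\EE^\vee\otimes\omega_X)$ is the dual of $H^{n-q}_Y(X,\EE)$. Since $X$
is projective, the local cohomology sequence shows that $H^i(U,\EE)$ is finite
dimensional if and only if $H^{i+1}_Y(X,\EE)$ is. The condition on $U$ thus
says that every vector bundle on $X$ has finite dimensional cohomology on $\hX$
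in degrees $1,\dots,n-1$. The higher degrees vanish because $\dim Y<n$. Now
apply Theorem \ref{cohom} to each connected component of $Y$ of positive
dimension.
\end{proof}

We end with examples showing that the conditions above cannot be weakened.

\begin{example}
Let $C$ be a fibre of $\PP^1\times\mathbb{A}^1\to\mathbb{A}^1$. The nonempty
curves supported on $C$ are the divisors $mC$, of genus $1-m$, and $C$ is not
exceptional. So the bound $-m(Z)$ in Theorem \ref{criterion} cannot be raised
by one, and the second case of Theorem \ref{rates} occurs. If $L$ is the
pull-back of $\OO_{\PP^1}(1)$, then $H^1(\hX,L^{-1})=0$, so the square in
Theorem \ref{criterion}(2) is needed as well.
\end{example}

\begin{example}
Let $C$ be the exceptional curve of a small resolution of the threefold
$xy=z^2-t^{2w}$. Reid \cite[\S 5]{reid} shows that $C$ supports a curve $Z$ of
multiplicity $w$ whose structure sheaf is filtered by $w$ copies of $\OO_C$, so
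that $p_a(Z)=1-w$. Thus no universal constant can serve as the meaning of
``sufficiently large'' in Theorem \ref{criterion}, even for smooth rational
curves in smooth threefolds.
\end{example}

\begin{example}
Let $X$ be the total space of a non-torsion line bundle $M$ of degree zero on a
complex elliptic curve $C$, which we identify with the zero section. A compact
curve disjoint from $C$ would trivialize $M$ on a finite cover, so $C$ is
isolated. Every divisor $mC$ has genus one, and
$H^1(\hX,\OO_{\hX})=\prod_{j\geq0}H^1(C,M^{-j})$ has dimension one.
Nevertheless $C^2=0$, so $C$ is not exceptional. Hence an upper bound on the
genus is not enough in Corollary \ref{isolated}, and the structure sheaf alone
cannot replace the line bundles of Theorem \ref{cohom}(3).
\end{example}

\end{document}
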